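\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem,geometry,hyperref}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\db}{\bar\partial}
\newcommand{\cJ}{\mathcal J}
\newcommand{\oM}{\overline M}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sO}{\mathscr O}
\newcommand{\sU}{\mathscr U}
\newcommand{\sW}{\mathscr W}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollaryx}[theoremx]{Corollary}
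\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label={\upshape(\roman*)}}

\title[Singular limits and smooth moduli]{Hyperholomorphic bundles: singular limits and smooth moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the normalised Donaldson--Uhlenbeck compactification of a moduli space of stable projectively hyperholomorphic bundles on a projective hyper-K\"ahler manifold. We prove that it is smooth, and that the $L^2$ hyper-K\"ahler metric extends, at every limit which is slope-stable and locally free in codimension two. This gives a higher-dimensional form of Mukai's smoothness theorem in which the limiting sheaves may be singular. We also show that singular stable limits occur, on manifolds of generalised Kummer type of every dimension $2n\geq4$.
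\end{abstract}

\maketitle

\section*{Introduction}

Let $(X,h)$ be a polarised hyper-K\"ahler manifold of dimension $2n\geq 4$. Let $M$ be an irreducible component, with its reduced structure, of a moduli space of slope-stable vector bundles on $X$. Suppose that these bundles $\sE$ are \emph{projectively hyperholomorphic}, that is, $c_2(\End\sE)$ is invariant under the action of $\SU(2)$ determined by $h$. Verbitsky proved that the normalisation of $M$ is smooth and that its $L^2$ metric is hyper-K\"ahler \cite{Ver96,Ver99}. The problem we address, raised in \cite[\S1.1.2, Problem 1]{Ver97}, is to complete it to a compact hyper-K\"ahler space. The difficulty specific to higher dimension is that a limit of stable bundles may be stable and still have a singular reflexive hull.

We work with the normalisation $\oM$ of the closure of $M$ in the Donaldson--Uhlenbeck compactification. This is a projective variety \cite{GT17,GSTW21}. Each point $p\in\oM$ determines a slope-polystable reflexive sheaf $\sF_p$ and an effective cycle $Z_p$ of codimension two, along which curvature concentrates.

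\begin{theoremx}\label{thm:A}
Let $p\in\oM$ be a point such that $\sF_p$ is slope-stable and $Z_p=0$. Then $\oM$ is smooth at $p$, and the $L^2$ metric extends to a smooth hyper-K\"ahler metric on a neighbourhood of $p$.
\end{theoremx}

In algebraic terms, the hypothesis says that $p$ comes from a slope-stable torsion-free sheaf which is locally free in codimension two. Nothing else is assumed about its singularities. Nor are deformations assumed to be unobstructed, which can fail even for the tangent bundle \cite{Bot26}. When $\sF_p$ is a bundle belonging to $M$, we recover Verbitsky's desingularisation theorem.

The proof starts from the quadratic model for the deformations of a hyperholomorphic bundle, which gives $M$ a preferred formal chart at each general point. We show that every Taylor coefficient of this chart stays bounded, away from the singularities of $\sF_p$, as the centre tends to $p$. The limit is a formal chart of $\oM$ at $p$.

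\subsection*{Compact moduli spaces}
The components of $Z_p$ are trianalytic, so their occurrence is a property of $X$ that can often be excluded. We obtain the following counterpart of Mukai's theorem for symplectic surfaces \cite{Muk84}.

\begin{corollaryx}\label{cor:B}
Assume that
\begin{enumerate}
\item $X$ has no trianalytic subvariety of codimension two;
\item every slope-semistable sheaf with the Chern character of the bundles in $M$ is slope-stable.
\end{enumerate}
Then $\oM$ is a smooth projective variety, and the $L^2$ metric extends to a hyper-K\"ahler metric on all of $\oM$.
\end{corollaryx}

A finite \'etale cover of $\oM$ is then a product of an abelian variety and irreducible holomorphic symplectic manifolds. Condition (i) holds for a very general polarised manifold of $\mathrm{K3}^{[n]}$-type (Example \ref{ex:K3n}).

Compact hyper-K\"ahler components have been constructed for particular Chern characters by Bottini \cite{Bot24}, O'Grady \cite{OG26}, and Bignami, Buelli, Mac\'ias Tarr\'io, Vacca and Zuliani \cite{BBM26}. In each case all the sheaves in the component are locally free. The general approach of \cite{Ver97} also goes through local freeness. For bundles with invariant first Chern class, that paper asserts that a hyperholomorphic degeneration with isolated singularities is again a bundle, and deduces compactness under stability and genericity hypotheses \cite[\S1.1.3]{Ver97}. We do not use that assertion.

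\subsection*{Singular limits}
O'Grady has drawn attention to the absence of singular sheaves from the known examples, and asked where they have gone \cite[\S1.2]{OG26}. They do occur, so compactness for projectively hyperholomorphic bundles cannot be reduced to local freeness.

\begin{theoremx}\label{thm:C}
For every $n\geq2$ there are a polarised manifold $(X,h)$ of generalised Kummer type and dimension $2n$, a component $M$ parametrising bundles of rank $2n+2$, and a point $p\in\oM$ with the following properties. Condition \textup{(ii)} of Corollary \ref{cor:B} holds, $Z_p=0$, and the slope-stable reflexive sheaf $\sF_p$ fails to be locally free at exactly one point.
\end{theoremx}

We treat untwisted bundles on projective manifolds only. We make no claim at points where $\sF_p$ is strictly polystable or $Z_p\neq0$. On a K3 surface, both kinds of points can be singular.

\subsection*{Outline}
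Section \ref{sec:DU} collects the properties of $\oM$ that we need. In Section \ref{sec:charts} we construct the formal charts. Section \ref{sec:Hartogs} contains the analytic input, an estimate of Hartogs type whose constants do not depend on the connection. Theorem \ref{thm:A} is proved in Section \ref{sec:smooth}, and Corollary \ref{cor:B} and Theorem \ref{thm:C} in Section \ref{sec:examples}.

\section{The Donaldson--Uhlenbeck compactification}\label{sec:DU}

The manifold $X$ is simply connected and $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$. In particular $H^1(X,\sO_X)=0$ and $H^2(X,\sO_X)=\mathbb C\bar\sigma$. We give $X$ the Ricci-flat metric in the class $h$. Write $I$ for the given complex structure and $J$ for a parallel one anticommuting with it, and normalise $\sigma=\omega_J+\sqrt{-1}\,\omega_{IJ}$. The unit quaternions act on forms and on cohomology, and \emph{invariant} always refers to this action. A subvariety is \emph{trianalytic} if it is analytic for all the parallel complex structures. This holds if and only if its class is invariant \cite{Ver95}.

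A unitary connection over an open subset of $X$ is \emph{projectively hyperholomorphic} if its curvature has type $(1,1)$ and the trace-free part of the curvature is invariant. The Hermite--Einstein connection of every bundle in $M$ has this property, by Verbitsky's criterion \cite[\S2]{Ver96} applied to the endomorphism bundle.

The following theorem gathers the results of Greb, Sibley, Toma and Wentworth that we use. They build on \cite{Tia00,BS94,GT17}.

\begin{theorem}[\cite{GSTW21}]\label{thm:DU}
The space $\oM$ is a normal projective variety. Moreover:
\begin{enumerate}
\item The map $p\mapsto(\sF_p,Z_p)$ has finite fibres, and the sheaves $\sF_p$ form a bounded family. Each $\sF_p$ is the double dual of the Jordan--H\"older graded sheaf of a slope-semistable limit of bundles in $M$.
\item Suppose that bundles $\sE_i$ in $M$ tend to $p$. Up to a subsequence and unitary gauge transformations, their Hermite--Einstein connections converge in $C^\infty_{\rm loc}$ on $X\setminus(|Z_p|\cup\Sing\sF_p)$ to the admissible Hermite--Einstein connection of $\sF_p$.
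\item In that situation the forms $\mathrm{ch}_2(\sE_i)$ converge as currents. The limit differs from the form $\mathrm{ch}_2(\sF_p)$ by the current of integration over $Z_p$, up to sign.
\end{enumerate}
\end{theorem}

Projectivity holds because the projective space of \cite{GT17} maps finitely and birationally onto the gauge-theoretic compactification, so the two have the same normalisation.

\begin{lemma}[{cf.\ \cite[Claim 3.16]{Ver97}}]\label{lem:trianalytic}
For every $p\in\oM$, the components of $Z_p$ are trianalytic, and $\Sing\sF_p$ has complex codimension at least four.
\end{lemma}

\begin{proof}
The connection on $\det\sE_i$ does not depend on $i$. By Theorem \ref{thm:DU}(iii), the current $[Z_p]$ is therefore computed from the trace-free parts of the curvatures, and so it is invariant. Hence the tangent spaces of each component are quaternionic, and the class of each component is invariant.

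Put $S=\Sing\sF_p$. On a small ball, twist the connection of $\sF_p$ by a line bundle with connection so as to cancel the trace of its curvature. Off $S$, the result has square-integrable curvature and is Hermite--Einstein for both $I$ and $J$. By \cite[Thm.~2]{BS94}, for either complex structure the holomorphic bundle extends to a reflexive sheaf, which is locally free exactly where the connection extends smoothly. Thus $S$ is also $J$-analytic. Its tangent space at a general point of a component of top dimension is stable under $I$ and $J$, so its complex codimension is even. The codimension is at least three because $\sF_p$ is reflexive.
\end{proof}

As in \cite{GSTW21}, we distinguish points of $\oM$ by restricting sheaves to surfaces.

\begin{lemma}\label{lem:restriction}
For $d\gg0$, let $\Sigma\subset X$ be a smooth surface cut out by $2n-2$ divisors in $|dh|$. If $\sF_p$ and $\sF_q$ are locally free along $\Sigma$, then the restriction map
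\[
\Hom(\sF_p,\sF_q)\to\Hom(\sF_p|_\Sigma,\sF_q|_\Sigma)
\]
is bijective. The bound on $d$ is independent of $p$ and $q$.
\end{lemma}

\begin{proof}
By boundedness there are presentations
\[
\sO_X(-k_1h)^{\oplus N_1}\to\sO_X(-k_0h)^{\oplus N_0}\to\sF_p\otimes\sF_q^\vee\to0
\]
with $k_0,k_1$ independent of $p,q$. Since $\sF_q$ is reflexive, $\Hom(\sF_p,\sF_q)$ is the kernel of $H^0(\sO_X(k_0h))^{\oplus N_0}\to H^0(\sO_X(k_1h))^{\oplus N_1}$. The presentation restricts to $\Sigma$ and gives the same description there. For $d>\max(k_0,k_1)$, the Koszul resolution and Kodaira vanishing show that $H^0(\sO_X(k_jh))\to H^0(\sO_\Sigma(k_jh))$ is bijective.
\end{proof}

\section{Local structure of \texorpdfstring{$M$}{M} at a general bundle}\label{sec:charts}

Let $\sE$ be a bundle with a projectively hyperholomorphic connection over an open subset of $X$. Write $\mathcal A^{0,q}$ for the smooth $(0,q)$-forms with values in $\End\sE$. We let $J$ act multiplicatively on forms, and set
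\[
\cJ b=J(b^*),\qquad \db_J=J^{-1}\partial J=\cJ^{-1}\db\cJ,\qquad D=(\db,\db_J).
\]
Here $b^*$ is obtained by conjugating the form and taking the adjoint of the endomorphism. Thus $\cJ$ is an antilinear isometry of $\mathcal A^{0,q}$, with square $-1$ when $q=1$. We recall three facts from \cite[\S4]{Ver96}.
\begin{enumerate}[label={\upshape(H\arabic*)}]
\item\label{H1} The operators $\db$ and $\db_J$ are anticommuting derivations of square zero.
\item\label{H2} For $b\in\mathcal A^{0,1}$, the section $\db^*b$ is a constant multiple of the contraction of $\db_Jb$ with $\bar\sigma$. Hence $D$ satisfies interior elliptic estimates on $\mathcal A^{0,1}$.
\item\label{H3} If $\sE$ is defined on all of $X$, then $\db$ and $\db_J$ have the same harmonic forms. A form which is closed for both operators and exact for one of them lies in the image of $\db\db_J$.
\end{enumerate}

Let $M^\circ\subset M$ be the dense open set on which the reduced moduli space is smooth, viewed also as an open subset of $\oM$. For $\sE\in M^\circ$ we regard the tangent space $T_\sE$ of $M^\circ$ as a space of harmonic forms in $\mathcal A^{0,1}$. The next lemma is a form of Verbitsky's theorem that the deformation space is a quadratic cone \cite[\S6]{Ver96}; see also \cite{MO23}. We give the proof because we need the shape of the higher coefficients.

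\begin{lemma}\label{lem:chart}
For $\sE\in M^\circ$, the space $T_\sE$ is stable under $\cJ$. There are homogeneous polynomial maps $a_k\colon T_\sE\to\mathcal A^{0,1}$ of degree $k\geq1$, with $a_1(t)=t$, such that for $k\geq 2$
\begin{equation}\label{eq:MC}
\db a_k=-\sum_{j=1}^{k-1}a_j\wedge a_{k-j},\qquad a_k\in\operatorname{im}\db_J .
\end{equation}
The formal family $\db+\sum_ka_k(t)$ identifies the completion of $T_\sE$ at $0$ with that of $M^\circ$ at $\sE$.
\end{lemma}

\begin{proof}
Let $Q$ be the cone of harmonic $t\in\mathcal A^{0,1}$ for which $t\wedge t$ has zero harmonic part. A tangent vector to an arc has zero primary obstruction, so $T_\sE\subset Q$.

Conversely, let $t\in Q$ and solve \eqref{eq:MC} by induction. The right-hand side is $\db$-closed by the preceding equations, and $\db_J$-closed because each $a_j$ is. For $k=2$ it is $\db$-exact, since $t\in Q$. For $k\geq3$ it is $\db_J$-exact, since every product has a $\db_J$-exact factor. By \ref{H3} it equals $\db\db_J\xi_k$, and we put $a_k=\db_J\xi_k$. We obtain a formal arc in the moduli space with tangent vector $t$. The arc factors through the reduction, so $t\in T_\sE$.

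Thus $Q=T_\sE$. It is stable under $\cJ$, because $\cJ$ preserves harmonic forms and $\cJ t\wedge\cJ t=-\cJ(t\wedge t)$. If $\xi_k$ is chosen by a fixed linear right inverse of $\db\db_J$, then $a_k$ is polynomial in $t$. The resulting formal map to the moduli space again factors through the reduction, and its differential is the identity.
\end{proof}

In particular $\dim M=2m$ is even. On $M^\circ$ the $L^2$ metric $g_M$ is hyper-K\"ahler, with second complex structure $\cJ$ \cite[Thm.~6.3]{Ver96}. We normalise its holomorphic symplectic form $\sigma_M$ by
\begin{equation}\label{eq:sigmaM}
\sigma_M(a,\cJ b)=\langle a,b\rangle_{L^2}.
\end{equation}

\section{A Hartogs estimate}\label{sec:Hartogs}

The following hypothesis is in force in this section and the next.

\begin{assumption}\label{ass}
The point $p\in\oM$ has $Z_p=0$, and $\sF=\sF_p$ is slope-stable.
\end{assumption}

Put $S=\Sing\sF$ and $X^*=X\setminus S$, and let $s$ be the distance to $S$, with $s=1$ if $S$ is empty. By Lemma \ref{lem:trianalytic}, $\dim_{\mathbb R}S\leq4n-8$. We may therefore fix a surface $\Sigma\subset X^*$ as in Lemma \ref{lem:restriction}. By that lemma, $\sF|_\Sigma$ is simple.

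Our weight is a Riesz potential of $S$. Such potentials serve a similar purpose in the removable singularity theorems of Harvey and Lawson \cite{HL14}.

\begin{lemma}\label{lem:barrier}
There are a smooth function $\psi$ on $X^*$, tending to $-\infty$ along $S$, and constants $c,C>0$ such that
\[
\tr_P\nabla^2\psi\geq c\,s^{-3}-C
\]
for every tangent subspace $P$ of real codimension four.
\end{lemma}

\begin{proof}
We may assume $S\neq\emptyset$. Let $\delta$ be a smooth function on $X\times X$ which equals the squared distance near the diagonal and is positive off it. Put $\beta=2n-\frac72$ and $f_y=-\delta(\cdot,y)^{-\beta}$. Then
\[
\nabla^2f_y=\beta\delta^{-\beta-1}\bigl(\nabla^2\delta-(\beta+1)\delta^{-1}d\delta\otimes d\delta\bigr).
\]
Near $y$, the Hessian $\nabla^2\delta$ is twice the metric up to $O(\delta)$, and $|d\delta|^2=4\delta$. The trace over $P$ of the bracket is thus at least
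\[
2(4n-4)-4(\beta+1)-O(\delta)=2-O(\delta).
\]
Hence $\tr_P\nabla^2f_y\geq\beta\delta^{-\beta-1}-C$ on $X\setminus\{y\}$, uniformly in $y$.

Let $\mu$ be the sum of the volume measures of the irreducible components of $S$, and set $\psi=\int_Sf_y\,d\mu(y)$. By Lelong's lower bound, a ball of small radius $\rho$ centred on $S$ has measure at least $c\rho^{4n-8}$. For $x$ close to $S$, apply this to the ball of radius $s(x)$ about a nearest point of $S$. It gives $\psi(x)\leq-c\,s^{-1}$ and $\int\delta(x,y)^{-\beta-1}d\mu(y)\geq c\,s^{-3}$.
\end{proof}

To $b\in\mathcal A^{0,1}$ we attach the scalar $(0,2)$-form $\eta_b=\tr(b\wedge\cJ b)$. It is positive in the quaternionic sense studied in \cite{Ver10}, and it satisfies
\begin{equation}\label{eq:deta}
\db\eta_b=\tr(\db b\wedge\cJ b)-\tr(b\wedge\cJ\db_Jb).
\end{equation}
No curvature appears in this formula, which is why the next estimate is uniform.

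\begin{proposition}\label{prop:Hartogs}
There are a compact set $K_0\subset X^*$ and a constant $C$ with the following property. For every compact $K\subset X^*$ there are a compact $K'\subset X^*$ and a constant $C_K$ such that
\[
\int_Ks^{-3}|b|^2\leq C\int_{K_0}|b|^2+C_K\int_{K'}|Db|^2
\]
for every projectively hyperholomorphic connection over $X^*$ and every $b\in\mathcal A^{0,1}$.
\end{proposition}

\begin{proof}
Let $f$ be a real function on $X^*$ such that $df$ has compact support, and put $\nu=\bar\sigma^{n-2}\wedge\sigma^n$. We first compute $\db\db_Jf\wedge\eta_b\wedge\nu$ at a point. If $b_\lambda$ are the components of $b$ in a unitary basis of $\End\sE$, then $\eta_b=\sum_\lambda b_\lambda\wedge J\bar b_\lambda$. For a given $\lambda$, choose a unitary basis $\zeta_1,\dots,\zeta_{2n}$ of $(0,1)$-forms with
\[
J\bar\zeta_{2k-1}=\zeta_{2k},\qquad b_\lambda=|b_\lambda|\,\zeta_1.
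\]
Then $b_\lambda\wedge J\bar b_\lambda=|b_\lambda|^2\zeta_1\wedge\zeta_2$, and $\bar\sigma$ is a fixed multiple of $\sum_k\zeta_{2k-1}\wedge\zeta_{2k}$. The coefficient of $\zeta_{2k-1}\wedge\zeta_{2k}$ in $\db\db_Jf$ is $-f_{2k-1,\overline{2k-1}}-f_{2k,\overline{2k}}$, a fixed multiple of the trace of $\nabla^2f$ over the $k$th quaternionic line. Only the terms with $k\geq2$ survive in the product. Therefore
\[
\db\db_Jf\wedge\eta_b\wedge\nu=c_n\sum_\lambda|b_\lambda|^2\,\tr_{P_\lambda}\nabla^2f\;\mathrm{vol},
\]
where $c_n\neq0$ and $P_\lambda$ is the orthogonal complement of the quaternionic line determined by $b_\lambda$. Stokes' theorem and \eqref{eq:deta} now give
\begin{equation}\label{eq:Stokes}
\int\sum_\lambda|b_\lambda|^2\,\tr_{P_\lambda}\nabla^2f\leq C\int|df|\,|b|\,|Db| .
\end{equation}

Take $f=\chi(\psi)$, where $\chi$ is smooth and convex, $0\leq\chi'\leq1$, $\chi'=0$ near $-\infty$, and $\chi'=1$ on $\psi(K)$. The support $K'$ of $\chi'(\psi)$ is compact in $X^*$, and $\nabla^2f\geq\chi'(\psi)\nabla^2\psi$. Choose $K_0=\{s\geq s_0\}$, with $s_0$ so small that the lower bound in Lemma \ref{lem:barrier} exceeds $\frac c2s^{-3}$ outside $K_0$. Then \eqref{eq:Stokes} yields
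\[
\int\chi'(\psi)s^{-3}|b|^2\leq C\int_{K_0}|b|^2+C\int\chi'(\psi)|d\psi|\,|b|\,|Db|,
\]
with $C$ independent of $\chi$. The last term is at most half of the left-hand side plus $C\int_{K'}s^3|d\psi|^2|Db|^2$.
\end{proof}

It follows that the norm of a solution of $Db=0$ can be computed on $\Sigma$ alone.

\begin{lemma}\label{lem:localisation}
There is a constant $c_\Sigma\neq0$ for which the pairing
\[
\Omega(a,b)=c_\Sigma\int_\Sigma\tr(a\wedge b)\wedge\sigma
\]
has the following property. For any projectively hyperholomorphic connection over $X^*$, every $b\in\mathcal A^{0,1}$ with $Db=0$ is square-integrable, and $\Omega(b,\cJ b)=\|b\|_{L^2(X^*)}^2$.
\end{lemma}

\begin{proof}
Letting $K$ exhaust $X^*$ in Proposition \ref{prop:Hartogs} shows that $s^{-3}|b|^2$ is integrable. So $\eta_b$ defines a current on $X$. It is $\db$-closed on $X^*$ by \eqref{eq:deta}. It is also closed across $S$, because cutting off at distance $\varepsilon$ produces an error of order $\int_{s\leq2\varepsilon}s^{-1}|b|^2$.

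The class of $\eta_b$ in $H^2(X,\sO_X)$ is $\lambda\bar\sigma$ for some $\lambda$. Integrating against $\bar\sigma^{n-1}\wedge\sigma^n$ shows that $\lambda$ is a fixed non-zero multiple of $\|b\|^2$. On $X^*$ the smooth form $\eta_b-\lambda\bar\sigma$ is exact as a current, hence also as a smooth form. Thus $\int_\Sigma\eta_b\wedge\sigma=\lambda\int_\Sigma\bar\sigma\wedge\sigma$. The last integral is a positive multiple of $\int_X\sigma\bar\sigma h^{2n-2}$, which is not zero.
\end{proof}

Now let $\sE_i\in M^\circ$ tend to $p$. By Theorem \ref{thm:DU}(ii) we may pass to a subsequence and identify the Hermitian bundles $\sE_i$ and $\sF$ over $X^*$ so that the connections converge. We write $\db_i$ and $D_i$ for the operators of $\sE_i$. A sequence of forms is called \emph{locally bounded} if it is bounded in every $C^k$ norm on every compact subset of $X^*$.

\begin{proposition}\label{prop:bounded}
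Let $b_i\in\mathcal A^{0,1}$ be such that $D_ib_i$ is locally bounded. Suppose that either $b_i$ is bounded in $L^2(K_0)$, or each $b_i$ is $\db_J$-exact for the connection of $\sE_i$. Then $b_i$ is locally bounded.
\end{proposition}

\begin{proof}
In the first case, Proposition \ref{prop:Hartogs} gives local $L^2$ bounds and \ref{H2} gives the rest. The elliptic estimates are uniform because the connections converge.

In the second case, suppose that $\|b_i\|_{L^2(K_0)}\to\infty$ along a subsequence, and put $u_i=b_i/\|b_i\|_{L^2(K_0)}$. Then $D_iu_i\to0$. By the first case we may assume that $u_i$ converges in $C^\infty_{\rm loc}$ to a form $u\neq0$ with $Du=0$.

By hypothesis $\cJ u_i=\db_i\xi_i$, and we may subtract a constant so that $\tr\xi_i$ has mean zero on $\Sigma$. Since $\sF|_\Sigma$ is simple, an inequality $\|\xi\|\leq C\|\db\xi\|$ holds in $L^2(\Sigma)$ for such sections. It persists for $\db_i$ when $i$ is large, so $\xi_i$ is bounded in $L^2(\Sigma)$. By Stokes' theorem,
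\[
\Omega(u_i,\cJ u_i)=c_\Sigma\int_\Sigma\tr\bigl((\db_iu_i)\,\xi_i\bigr)\wedge\sigma\longrightarrow0 .
\]
Hence $\Omega(u,\cJ u)=0$, contradicting Lemma \ref{lem:localisation}. So $b_i$ is bounded in $L^2(K_0)$, and the first case applies.
\end{proof}

\section{Local structure of \texorpdfstring{$\oM$}{the compactification} at a stable limit}\label{sec:smooth}

We keep Assumption \ref{ass} and put $V=H^1(\Sigma,\End\sF|_\Sigma)$. Since $\sF|_\Sigma$ is simple, it has a universal deformation, whose base is an analytic germ in $V$. More precisely, Kuranishi's slice theorem \cite[Ch.~VII]{Kob87} gives a neighbourhood $\mathcal N$ of $0$ in a Sobolev space of $\End\sF$-valued $(0,1)$-forms on $\Sigma$, and a bounded holomorphic map
\[
\kappa\colon\mathcal N\to V,\qquad\kappa(0)=0,
\]
whose differential at $0$ is the harmonic projection. On families of integrable operators $\db+\alpha$ with $\alpha\in\mathcal N$, including families over Artinian bases, $\kappa$ is the classifying map. Two such operators have the same image if and only if they define isomorphic bundles.

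\begin{lemma}\label{lem:finite}
On a suitable neighbourhood $U$ of $p$, restriction to $\Sigma$ defines a finite holomorphic map $z$ from $U$ to a neighbourhood of $0\in V$, with $z^{-1}(0)=\{p\}$. Its image $Y$ is irreducible of dimension $2m$ as a germ at $0$, and $z\colon U\to Y$ is the normalisation.
\end{lemma}

\begin{proof}
Fix a neighbourhood $N\Subset X^*$ of $\Sigma$ and a large integer $k$. If $U$ is small, every $\sE\in U\cap M^\circ$ has a unitary identification with $\sF$ over $N$ in which the two connections are as close in $C^k$ as we please. Otherwise some sequence would contradict Theorem \ref{thm:DU}(ii). Set
\[
z(\sE)=\kappa\bigl((\db_\sE-\db_\sF)|_\Sigma\bigr).
\]
This is the classifying map of the restrictions $\sE|_\Sigma$, so it is well defined and holomorphic. It is bounded, and hence extends to the normal space $U$, with $z(p)=0$.

Let $q\in U$ and choose bundles in $U\cap M^\circ$ tending to $q$. In the above gauges, a subsequence of their connections converges in $C^{k-1}$ over $N$. The limit defines a holomorphic bundle on $N$. By Theorem \ref{thm:DU}(ii) this bundle agrees with $\sF_q$ outside an analytic set of codimension at least two, and so on all of $N$ by reflexivity. Thus $\sF_q$ is locally free along $\Sigma$, and $z(q)$ classifies $\sF_q|_\Sigma$. The curvatures are bounded on $N$, so $Z_q$ does not meet $\Sigma$. Every subvariety of codimension two meets $\Sigma$, and therefore $Z_q=0$.

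By Lemma \ref{lem:restriction}, the value $z(q)$ now determines the pair $(\sF_q,Z_q)$. So $z$ is injective on $U\cap M^\circ$, and it has finite fibres by Theorem \ref{thm:DU}(i). After shrinking, $z$ is finite and $z^{-1}(0)=\{p\}$. The germ $(U,p)$ is normal, hence irreducible, and so its image is irreducible. A finite, generically injective map from a normal space is the normalisation of its image.
\end{proof}

It remains to prove that $Y$ is smooth. We do this by taking a limit of the charts of Lemma \ref{lem:chart}.

\begin{proposition}\label{prop:limit}
Let $\sE_i\in M^\circ$ tend to $p$. Identify $T_{\sE_i}$ isometrically with $\mathbb C^{2m}$, so that $\cJ$ becomes a fixed antilinear map $j$. Let $\gamma_i\in V[[t_1,\dots,t_{2m}]]$ be the expansion of $z$ in the formal chart at $\sE_i$. Then a subsequence of $\gamma_i$ converges coefficientwise to a series $\gamma$ with $\gamma(0)=0$ and injective linear term.
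\end{proposition}

\begin{proof}
Pass to a subsequence and choose gauges as for Proposition \ref{prop:bounded}. Let $a^{(i)}_k$ be the polynomials of Lemma \ref{lem:chart} for $\sE_i$. We claim that for each $k$ their coefficients are locally bounded.

For $k=1$ the coefficients are harmonic of norm one, so the first case of Proposition \ref{prop:bounded} applies. For $k\geq2$ they are $\db_J$-exact, and \eqref{eq:MC} gives
\[
D_ia_k^{(i)}=\Bigl(-\sum_{l=1}^{k-1}a^{(i)}_l\wedge a^{(i)}_{k-l},\;0\Bigr).
\]
The right-hand side is locally bounded by induction, so the second case applies. This proves the claim.

By a diagonal argument we may assume that $a_k^{(i)}\to a_k$ in $C^\infty_{\rm loc}$ for every $k$. Put $\alpha_i=(\db_i-\db_\sF)|_\Sigma$, which tends to $0$. We have
\[
\gamma_i(t)=\kappa\Bigl(\alpha_i+\sum_{k\geq1}a^{(i)}_k(t)|_\Sigma\Bigr).
\]
Each coefficient involves finitely many of the $a_k^{(i)}$ and finitely many derivatives of $\kappa$ at $\alpha_i$, so it converges. The linear term of the limit sends $t$ to the class of $a_1(t)|_\Sigma$ in $V$.

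Lemma \ref{lem:localisation} gives $\Omega\bigl(a_1^{(i)}(t),a_1^{(i)}(jt)\bigr)=|t|^2$. This identity involves only $\Sigma$, so it passes to the limit. On $\db$-closed forms $\Omega$ depends only on their classes in $V$. Hence the class of $a_1(t)|_\Sigma$ is non-zero for $t\neq0$.
\end{proof}

\begin{theorem}[Thm.~\ref{thm:A}]\label{thm:smooth}
Under Assumption \ref{ass}, the variety $\oM$ is smooth at $p$, and $(g_M,\sigma_M)$ extends to a smooth hyper-K\"ahler structure near $p$.
\end{theorem}

\begin{proof}
Take $\gamma_i\to\gamma$ as in Proposition \ref{prop:limit}. If a holomorphic function $f$ near $0\in V$ vanishes on $Y$, then $f\circ\gamma_i=0$ for large $i$, and hence $f\circ\gamma=0$. So $\gamma$ induces a homomorphism
\[
\widehat{\sO}_{Y,0}\to\mathbb C[[t_1,\dots,t_{2m}]].
\]
It is surjective because the linear term of $\gamma$ is injective. The completion of an analytic local domain is a domain, so by Lemma \ref{lem:finite} the source is a domain of dimension $2m$. The homomorphism is therefore an isomorphism. Thus $Y$ is smooth at $0$, and its normalisation $z\colon U\to Y$ is an isomorphism near $p$.

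We turn to the metric. Along every sequence in $M^\circ$ tending to $p$, the differentials of $z$, written in $g_M$-orthonormal frames, have a subsequence with injective limit. After shrinking $U$, it follows that $g_M$ is uniformly equivalent on $U\cap M^\circ$ to a smooth metric on $U$. By \eqref{eq:sigmaM}, both $\sigma_M$ and its inverse are bounded. Hence $\sigma_M$ extends to a holomorphic symplectic form on $U$.

The K\"ahler form of $g_M$ has bounded coefficients and is closed off a proper analytic subset, so it is a closed positive current on $U$. Near $p$ it equals $dd^c\varphi$, where $\varphi$ is plurisubharmonic and has bounded Laplacian. In particular $\varphi\in W^{2,l}_{\rm loc}$ for every finite $l$. The equation
\[
(dd^c\varphi)^{2m}=c\,\sigma_M^m\wedge\bar\sigma_M^m,
\]
with $c$ constant, holds almost everywhere by \eqref{eq:sigmaM}, and hence in the weak sense. Its right-hand side is a smooth positive volume form. By \cite{Wan12}, a continuous plurisubharmonic weak solution of such an equation with bounded Laplacian is of class $C^{2,\alpha}$ for some $\alpha>0$. Schauder theory then shows that $\varphi$ is smooth. So $g_M$ extends smoothly, and $\sigma_M$ is parallel by continuity.
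\end{proof}

\begin{remark}
The argument needs bounds on all the Taylor coefficients. On the curve $y^2=x^{2k+1}$, the function $y$ has $k$ bounded derivatives with respect to $x$, and yet the curve is singular. No uniform radius of convergence is needed, however. This is why it does no harm that Proposition \ref{prop:Hartogs} enlarges the compact set at each step.
\end{remark}

\section{Examples and applications}\label{sec:examples}

\subsection*{Compact moduli spaces}
We first give conditions under which Assumption \ref{ass} holds at every point.

\begin{corollary}[Cor.~\ref{cor:B}]
Suppose that $X$ has no trianalytic subvariety of codimension two, and that every slope-semistable sheaf with the Chern character of the bundles in $M$ is slope-stable. Then $\oM$ is smooth and projective, and $g_M$ extends to a hyper-K\"ahler metric on $\oM$.
\end{corollary}

\begin{proof}
For every $p$ we have $Z_p=0$ by Lemma \ref{lem:trianalytic}, and $\sF_p$ is stable by Theorem \ref{thm:DU}(i). Apply Theorem \ref{thm:smooth}.
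\end{proof}

\begin{example}[$\mathrm{K3}^{[n]}$-type]\label{ex:K3n}
Let $(X,h)$ be a very general polarised manifold of $\mathrm{K3}^{[n]}$-type, and let $Z\subset X$ be trianalytic. Consider the action of $\mathfrak{so}(H^2(X))$ on cohomology. The Hodge class $[Z]$ is annihilated by the special Mumford--Tate algebra $\mathfrak{so}(h^\perp)$; see \cite{GKLR22}. It is also annihilated by $\mathfrak{su}(2)$, which does not fix $h$. Since $\mathfrak{so}(h^\perp)$ is a maximal subalgebra, $[Z]$ is annihilated by all of $\mathfrak{so}(H^2(X))$. So $Z$ is trianalytic for every K\"ahler class.

Such subvarieties persist under all deformations \cite{SV15}, whereas a generic manifold of $\mathrm{K3}^{[n]}$-type has no proper subvariety of positive dimension \cite{Ver98}. Hence condition (i) of Corollary \ref{cor:B} holds on $(X,h)$.
\end{example}

\subsection*{Singular limits on manifolds of Kummer type}
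Put $r=2n+2$. Let $A$ be an abelian surface with $\NS(A)=\mathbb ZH$, where $H$ is ample and $H^2=3r$. The Mukai pairing is $\langle(x,l,y),(x',l',y')\rangle=ll'-xy'-x'y$. Consider
\[
\mathbf v=(r,H,1),\qquad\mathbf w=(-1,0,0),\qquad\mathbf h=(0,H,3).
\]
They satisfy $\mathbf v^2=r$, $\langle\mathbf v,\mathbf w\rangle=1$, $\langle\mathbf v,\mathbf h\rangle=0$ and $\langle\mathbf w,\mathbf h\rangle=3$.

Let $\mathcal M$ be the moduli space of semistable sheaves on $A$ with Mukai vector $\mathbf v$. These sheaves are slope-stable, because $H$ generates $\NS(A)$. They are locally free, because otherwise the double dual would have a Mukai vector of square at most $r-2r<0$. Since $\langle\mathbf v,\mathbf w\rangle=1$, there is a universal bundle.

The manifold $\mathcal M$ has dimension $2n+4$. Let $X$ be a fibre of its Albanese map, $\sU$ the universal bundle on $A\times X$, and $\pi\colon A\times X\to X$ the projection. Let $\theta(\mathbf x)$ be the component of $\pi_*(\mathrm{ch}(\sU)\,\mathbf x^\vee)$ in $H^2(X)$. By \cite[Thms.~0.1 and 0.2]{Yos01}, $X$ is of generalised Kummer type and dimension $2n$, and $\theta$ restricts to a Hodge isometry $\mathbf v^\perp\to H^2(X,\mathbb Z)$ for the Beauville--Bogomolov form $q_X$.

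Give $A$ the flat metric in the class $H$. Then $\mathcal M$ is a moduli space of instantons, and its $L^2$ metric is hyper-K\"ahler. The tangent bundle of $X$ is the common kernel of the parallel $1$-forms on $\mathcal M$, so $X$ is a hyper-K\"ahler submanifold. Its K\"ahler class is proportional to $\pi_*(c_2(\End\sU)\,H)$ \cite[\S6.5]{DK90}, and this class equals $2r\,\theta(\mathbf h)$. We take $h=\pm\theta(\mathbf h)$, with the sign that makes it ample.

For $\sG\in\mathcal M$, set
\[
\sW_\sG=R^1\pi_*(\sG^\vee\otimes\sU).
\]
Sheaves of this kind were studied by Markman \cite{Mar23}. For $\sE\in X$ different from $\sG$, we have $\Hom(\sG,\sE)=\Ext^2(\sG,\sE)=0$. Hence $\sW_\sG$ is locally free of rank $\mathbf v^2=r$ on $X\setminus\{\sG\}$. In particular it is a vector bundle when $\sG\notin X$.

\begin{lemma}\label{lem:W}
The following hold.
\begin{enumerate}
\item A slope-semistable sheaf on $(X,h)$ with the rank and first Chern class of $\sW_\sG$ is slope-stable.
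\item If $\sG\in X$, then $\sW_\sG$ is reflexive and is not locally free at $\sG$.
\item On $X\setminus\{\sG\}$, the bundle $\sW_\sG$ has a projectively hyperholomorphic Hermite--Einstein connection, which depends smoothly on $\sG$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The degree of a class $l$ is proportional to $q_X(l,h)$. If $(x,kH,y)\in\mathbf v^\perp$, then $x=r(3k-y)$, so its pairing $3rk-3x$ with $\mathbf h$ is divisible by $3r$. Thus $\deg l=q_X(l,h)/3r$ takes integer values on $\NS(X)$. By Grothendieck--Riemann--Roch,
\[
-c_1(\sW_\sG)=\theta(\mathbf v)=\theta(\mathbf v-r\mathbf w)+r\,\theta(\mathbf w).
\]
Here $\theta(\mathbf w)\in\NS(X)$, while $\mathbf v-r\mathbf w$ lies in $\mathbf v^\perp$ and has pairing $-3r$ with $\mathbf h$. So $\deg\sW_\sG\equiv\pm1\pmod r$, and rank and degree are coprime.

(ii) The spaces $\Ext^k(\sG,\sG)$ have dimensions $1$, $r+2$, $1$. Over the local ring $(R,\mathfrak m)$ of $X$ at $\sG$, the complex $R\pi_*(\sG^\vee\otimes\sU)$ is therefore represented by a minimal complex
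\[
R\xrightarrow{\ d_0\ }R^{r+2}\xrightarrow{\ d_1\ }R.
\]
The map $d_0$ is injective, and $\mathfrak a=\operatorname{im}d_1$ is $\mathfrak m$-primary. The stalk of $\sW_\sG$ is $W=\ker d_1/\operatorname{im}d_0$. Since $\dim R\geq4$, we have $H^k_{\mathfrak m}(R)=0$ for $k\leq3$. It follows that
\[
H^0_{\mathfrak m}(W)=H^1_{\mathfrak m}(W)=0,\qquad H^2_{\mathfrak m}(W)\cong H^1_{\mathfrak m}(\mathfrak a)\cong R/\mathfrak a\neq0 .
\]
So $W$ has depth exactly two. As it is locally free on the punctured spectrum, it is reflexive and not free.

(iii) This is the usual curvature computation for the Nahm transform \cite{BvB89}, \cite[\S3.2]{DK90}. Represent tangent vectors to $X$ at $\sE$ by harmonic $1$-forms $a,b$ on $A$ with values in $\mathfrak{su}(\sE)$. The projective bundle $\mathbb P\sU$ carries the universal connection \cite[\S5.2]{DK90}, whose curvature has three components:
\begin{itemize}
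\item along $A$, the anti-self-dual curvature of $\mathbb P\sE$;
\item in the mixed directions, the evaluation of $a$ on tangent vectors of $A$;
\item along $X$, a constant multiple $\Xi(a,b)$ of $(\nabla^*\nabla)^{-1}\sum_\mu[a_\mu,b_\mu]$.
\end{itemize}
Each is invariant under the diagonal action of $\SU(2)$.

For $\sE\neq\sG$, let $\mathsf D$ be the Dirac operator from $\mathbb S^+\otimes\sG^\vee\otimes\sE$ to $\mathbb S^-\otimes\sG^\vee\otimes\sE$. The fibre of $\sW_\sG$ at $\sE$ is $\ker\mathsf D^*$. Orthogonal projection onto this kernel defines a unitary connection on $\mathbb P\sW_\sG$, compatible with the holomorphic structure. By the Gauss--Codazzi formula, its curvature, evaluated on $a,b$ and on $w,w'\in\ker\mathsf D^*$, is the sum of $\langle\Xi(a,b)w,w'\rangle$ and a constant multiple of
\[
\langle Ga^*w,b^*w'\rangle-\langle Gb^*w,a^*w'\rangle,\qquad G=(\mathsf D^*\mathsf D)^{-1}.
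\]
Here $a^*$ is Clifford multiplication from $\mathbb S^-$ to $\mathbb S^+$. The group $\SU(2)$ acts unitarily on $\mathbb S^+$ and trivially on $\mathbb S^-$, so $(ua)^*w=u(a^*w)$ for $u\in\SU(2)$. The connection on $\sG^\vee\otimes\sE$ is anti-self-dual and $A$ is flat, so $\mathsf D^*\mathsf D=\nabla^*\nabla$, which commutes with $u$. The curvature is therefore invariant.

Invariant $2$-forms are primitive. Rescaling the metric so that it induces a fixed Hermite--Einstein metric on the determinant thus gives the required connection. The construction is smooth in $(\sE,\sG)$ away from the diagonal.
\end{proof}

\begin{theorem}[Thm.~\ref{thm:C}]
The bundles $\sW_\sG$, for $\sG\in\mathcal M\setminus X$, are slope-stable and projectively hyperholomorphic. Let $M$ be a component containing them, and let $\sG_0\in X$. Then there is a point $p\in\oM$ with $Z_p=0$ and $\sF_p\cong\sW_{\sG_0}$. This sheaf is slope-stable and is singular exactly at $\sG_0$.
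\end{theorem}

\begin{proof}
By Lemma \ref{lem:W}(iii) the bundles are polystable and projectively hyperholomorphic, and by (i) they are stable. They lie in a single component $M$, because $\mathcal M\setminus X$ is irreducible.

Choose $\sG_i\in\mathcal M\setminus X$ tending to $\sG_0$. Lift the points $\sW_{\sG_i}$ to $\oM$ and let $p$ be the limit of a subsequence. By Lemma \ref{lem:W}(iii), the Hermite--Einstein connections converge smoothly on $X\setminus\{\sG_0\}$ to that of $\sW_{\sG_0}$. The cycle $Z_p$ has dimension $2n-2>0$ and is supported in $\{\sG_0\}$, so it is zero. The reflexive sheaves $\sF_p$ and $\sW_{\sG_0}$ agree outside codimension two, and hence are isomorphic. Finally $\sF_p$ is polystable, so it is stable by Lemma \ref{lem:W}(i), and its singular set is $\{\sG_0\}$ by (ii).
\end{proof}

In this example $M$ is not compact, although every semistable limit is stable. Theorem \ref{thm:smooth} shows that $\oM$ is nevertheless smooth and hyper-K\"ahler at each of the points $p$ just constructed.

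\begin{thebibliography}{GSTW21}

\bibitem[BS94]{BS94} S. Bando and Y.-T. Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, in Geometry and analysis on complex manifolds, World Scientific, 1994.

\bibitem[BBM+26]{BBM26} N. Bignami, L. Buelli, I. Mac\'ias Tarr\'io, R. Vacca and V. Zuliani, \emph{On moduli spaces of vector bundles on $K3^{[n]}$-type IHS manifolds}, arXiv:2606.23622.

\bibitem[Bot24]{Bot24} A. Bottini, \emph{O'Grady's tenfolds from stable bundles on hyper-K\"ahler fourfolds}, arXiv:2411.18528.

\bibitem[Bot26]{Bot26} A. Bottini, \emph{The tangent bundle of a generalized Kummer fourfold is obstructed}, arXiv:2608.24860.

\bibitem[BvB89]{BvB89} P. Braam and P. van Baal, \emph{Nahm's transformation for instantons}, Comm. Math. Phys. 122 (1989).

\bibitem[DK90]{DK90} S. Donaldson and P. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

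\bibitem[GSTW21]{GSTW21} D. Greb, B. Sibley, M. Toma and R. Wentworth, \emph{Complex algebraic compactifications of the moduli space of Hermitian Yang--Mills connections on a projective manifold}, Geom. Topol. 25 (2021).

\bibitem[GT17]{GT17} D. Greb and M. Toma, \emph{Compact moduli spaces for slope-semistable sheaves}, Algebr. Geom. 4 (2017).

\bibitem[GKLR22]{GKLR22} M. Green, Y.-J. Kim, R. Laza and C. Robles, \emph{The LLV decomposition of hyper-K\"ahler cohomology}, Math. Ann. 382 (2022).

\bibitem[HL14]{HL14} F. R. Harvey and H. B. Lawson, \emph{Removable singularities for nonlinear subequations}, Indiana Univ. Math. J. 63 (2014).

\bibitem[Kob87]{Kob87} S. Kobayashi, \emph{Differential geometry of complex vector bundles}, Princeton University Press, 1987.

\bibitem[Mar23]{Mar23} E. Markman, \emph{The monodromy of generalized Kummer varieties and algebraic cycles on their intermediate Jacobians}, J. Eur. Math. Soc. 25 (2023).

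\bibitem[MO23]{MO23} F. Meazzini and C. Onorati, \emph{Hyper-holomorphic connections on vector bundles on hyper-K\"ahler manifolds}, Math. Z. 303 (2023).

\bibitem[Muk84]{Muk84} S. Mukai, \emph{Symplectic structure of the moduli space of sheaves on an abelian or K3 surface}, Invent. Math. 77 (1984).

\bibitem[OG26]{OG26} K. O'Grady, \emph{HK manifolds of Type $K3^{[a^2+1]}$ as moduli spaces of projective bundles on HK manifolds of Type $K3^{[2]}$}, arXiv:2606.03775.

\bibitem[SV15]{SV15} A. Soldatenkov and M. Verbitsky, \emph{$k$-symplectic structures and absolutely trianalytic subvarieties in hyperk\"ahler manifolds}, J. Geom. Phys. 92 (2015).

\bibitem[Tia00]{Tia00} G. Tian, \emph{Gauge theory and calibrated geometry, I}, Ann. of Math. 151 (2000).

\bibitem[Ver95]{Ver95} M. Verbitsky, \emph{Tri-analytic subvarieties of hyperkaehler manifolds}, Geom. Funct. Anal. 5 (1995).

\bibitem[Ver96]{Ver96} M. Verbitsky, \emph{Hyperholomorphic bundles over a hyper-K\"ahler manifold}, J. Algebraic Geom. 5 (1996).

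\bibitem[Ver97]{Ver97} M. Verbitsky, \emph{Hyperholomorphic sheaves and new examples of hyperk\"ahler manifolds}, arXiv:alg-geom/9712012.

\bibitem[Ver98]{Ver98} M. Verbitsky, \emph{Trianalytic subvarieties of the Hilbert scheme of points on a K3 surface}, Geom. Funct. Anal. 8 (1998).

\bibitem[Ver99]{Ver99} M. Verbitsky, \emph{Hypercomplex varieties}, Comm. Anal. Geom. 7 (1999).

\bibitem[Ver10]{Ver10} M. Verbitsky, \emph{Positive forms on hyperk\"ahler manifolds}, Osaka J. Math. 47 (2010).

\bibitem[Wan12]{Wan12} Y. Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge--Amp\`ere equations}, Math. Res. Lett. 19 (2012).

\bibitem[Yos01]{Yos01} K. Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. 321 (2001).

\end{thebibliography}
\end{document}
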